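\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Ball}{{\mathbb B}}
\newcommand{\I}{\sqrt{-1}}
\newcommand{\ttt}{\mathfrak{t}}
\newcommand{\kkk}{\mathfrak{k}}
\newcommand{\Alc}{\mathfrak{A}}
\newcommand{\Bun}{\mathfrak{B}}
\newcommand{\Acal}{{\mathcal A}}
\newcommand{\Ccal}{{\mathcal C}}
\newcommand{\Hcal}{{\mathcal H}}
\newcommand{\Lcal}{{\mathcal L}}
\newcommand{\Mcal}{{\mathcal M}}
\newcommand{\Ncal}{{\mathcal N}}
\newcommand{\Pcal}{{\mathcal P}}
\newcommand{\Rcal}{{\mathcal R}}
\newcommand{\Vcal}{{\mathcal V}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
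\newcommand{\pr}{\operatorname{pr}}
\newcommand{\vol}{\operatorname{vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand\tria{\leavevmode\unskip\nobreak\hfill\quad\hbox{$\lhd$}}

\begin{document}

\title{Flat Connections and Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a criterion for a family of K\"ahler potentials to admit action-angle coordinates over a prescribed open convex set. The criterion asks for enough Laurent polynomials dominated by the potentials. It does not require a toric degeneration.

We apply it to the moduli space of flat $K$-connections on a compact oriented surface, where $K$ is any compact, simple, simply connected Lie group. For every pants decomposition, Goldman's twist flows extend to a free Hamiltonian action of a torus of half the dimension on a connected open subset of full measure. This subset is the product of the torus and the interior of a convex body. The body is cut out of a fiber product of Berenstein-Zelevinsky cones by the level filtration on conformal blocks. For $K={\rm SU}(2)$ this is the theorem of Jeffrey and Weitsman.
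\end{abstract}

\maketitle

\section{Introduction}

A potential attaches a convex set to an algebraic variety, and in good cases this set is the base of an integrable system. Alekseev, Berenstein, Hoffman and Li \cite{ABHL} showed that the dual Poisson-Lie group of a compact group $K$ has a scaling limit which is the product of a compact torus and the cone of the Berenstein-Kazhdan potential \cite{BK}. Their aim was to find, for every $K$, action-angle coordinates like those of the Gelfand-Zeitlin system. For coadjoint orbits this has since been achieved, first on subsets of almost full volume \cite{AHLL} and then on a dense subset \cite{HL}. In this paper we solve the corresponding problem for moduli spaces of flat connections on surfaces.

Let $K$ be a compact, simple, simply connected Lie group of rank $r$, and let $\Sigma$ be a closed oriented surface of genus $g\ge 2$. The smooth part $\Ncal(\Sigma)$ of the moduli space of flat $K$-connections on $\Sigma$ is a symplectic manifold of dimension $(2g-2)\dim K$ \cite{AB}. Cut $\Sigma$ along $3g-3$ curves into $2g-2$ pairs of pants. The conjugacy class of the holonomy along a curve is a point of the Weyl alcove, which we call the \emph{label} of the curve. By a theorem of Goldman \cite{Go}, the $(3g-3)r$ components of the labels Poisson commute. Their flows, the twist flows, define a torus action on the set where the holonomies are regular. To complete this system one needs
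$$
n=\tfrac12(\dim K-3r)
$$
more functions for each pair of pants. One has $n=0$ for ${\rm SU}(2)$, $n=1$ for ${\rm SU}(3)$, and $n=112$ for $E_8$.

For $K={\rm SU}(2)$ the alcove is the interval $[0,1]$, and the labels of a pair of pants fill the tetrahedron
\begin{equation}\label{JW}
a_1\le a_2+a_3,\quad a_2\le a_1+a_3,\quad a_3\le a_1+a_2,\qquad a_1+a_2+a_3\le 2 .
\end{equation}
Jeffrey and Weitsman \cite{JW1,JW2} proved that a dense open subset of $\Ncal(\Sigma)$ is the product of a torus and the interior of the polytope obtained by imposing \eqref{JW} on every pair of pants.

The first three inequalities in \eqref{JW} say when a triple tensor product contains an invariant, and the last one is the level condition of the fusion rules. Both make sense for every $K$. Invariants in $V_{\lambda_1}\otimes V_{\lambda_2}\otimes V_{\lambda_3}$ are counted by the points $(\lambda_1,\lambda_2,\lambda_3,x)$ of a lattice $\Lambda$ which lie in the Berenstein-Zelevinsky cone
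$$
\Ccal\subset \ttt^3\times\R^n .
$$
Here $\ttt$ is a Cartan subalgebra. The cone depends on a reduced word for the longest element of the Weyl group \cite{BZ}; see \cite{BK,GS} for descriptions of such cones by potentials. The conformal blocks of level $k$ select a finite subset $\Lambda(k)\subset\Ccal\cap\Lambda$. We let
$$
\Delta=\overline{\bigcup\nolimits_{k\ge1}\tfrac1k\,\Lambda(k)}\ \subset\ \Ccal
$$
be the corresponding Newton-Okounkov body. It is compact and convex, and it coincides with $\Ccal$ near the origin. For ${\rm SU}(2)$ it is the tetrahedron \eqref{JW}.

Given a pants decomposition $\Gamma$, take a copy of $\Delta$ for each pair of pants, and require that the labels on the two sides of each curve be dual to each other. This defines a convex body $\Delta_\Gamma$. The same conditions define a lattice $\Lambda_\Gamma$, and we put $\T_\Gamma=\Hom(\Lambda_\Gamma,\R/\Z)$. Write $\Delta_\Gamma^\circ$ for the interior of $\Delta_\Gamma$. The product $\Delta^\circ_\Gamma\times\T_\Gamma$ is open in $T^*\T_\Gamma$ and carries the standard symplectic form. Our main result is the following.

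\begin{theorem}\label{I1}
For every compact, simple, simply connected Lie group $K$ and every pants decomposition $\Gamma$ of $\Sigma$, there is a symplectic open embedding
$$
\Delta_\Gamma^\circ\times\T_\Gamma\longrightarrow \Ncal(\Sigma)
$$
whose image is dense and has full measure. It pulls back the label of each curve of $\Gamma$ to the corresponding linear function on $\Delta_\Gamma$.
\end{theorem}

Thus the twist flows are part of a single system of action-angle coordinates, with a convex base, on almost all of the moduli space. For a surface with $b$ boundary circles we let $\Ncal(\Sigma)$ be the moduli space of framed flat connections with regular boundary holonomies (Section \ref{modulisection}). Its symplectic quotients are the moduli spaces $\Mcal(\Sigma,a)$ with fixed boundary labels $a=(a_1,\dots,a_b)$.

\begin{theorem}\label{I2}
Theorem \ref{I1} holds for every compact connected oriented surface of negative Euler characteristic, and the boundary labels are among the action variables. If $a$ is a regular value of the boundary labels and $\Mcal(\Sigma,a)\neq\emptyset$, then an open subset of full measure in $\Mcal(\Sigma,a)$ is symplectomorphic to the product of a torus and the slice of $\Delta_\Gamma^\circ$ over $a$.
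\end{theorem}

Earlier work beyond ${\rm SU}(2)$ concerns the groups ${\rm SU}(n)$. Hurtubise and Jeffrey \cite{HJ} reduced the problem to a pair of pants. Manon \cite{Ma1} found toric degenerations of the algebras of ${\rm SL}_3$ conformal blocks. Biswas and Hurtubise \cite{BH} treat framed parabolic ${\rm SL}_n$-sheaves by means of a toric degeneration and the theorem of Harada and Kaveh \cite{HK}. To our knowledge, Theorems \ref{I1} and \ref{I2} are new for all other Lie types.

The method of \cite{HK} needs a finitely generated value semigroup, and we do not know that the semigroup formed by the sets $\Lambda(k)$ is finitely generated. Without this hypothesis, Kaveh \cite{Ka2} and Witt Nystr\"om \cite{WN} constructed toric domains of almost full volume in a smooth polarized variety. We build on the maximum construction of \cite{WN}. Three further things are needed here: one chart of full volume, smooth dependence on the real labels, and control across the walls on which the moduli spaces become singular.

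We obtain them from an analytic counterpart of the notion of domination used in \cite{ABHL}. Roughly, a Laurent polynomial $F$ is dominated by a K\"ahler potential $\varphi$ if $|F|^2e^{-\varphi}$ vanishes at infinity. Dominated polynomials allow us to make $\varphi$ torus invariant on a large region by changing it on a \emph{compact} set, so the singularities are never approached. We then show that Quillen's determinant provides K\"ahler potentials for all labels at once, and that these potentials dominate enough conformal blocks.

Two properties of the Jeffrey-Weitsman system are not established here for general $K$. We do not prove that $\Delta$ is a polytope, although it lies between two explicit polytopes, see \eqref{sandwich}. We also do not claim that the new action variables extend continuously to the whole moduli space.

Section 2 introduces families of K\"ahler potentials and domination. In Section 3 we prove the general embedding theorem. Section 4 constructs the body $\Delta$. In Section 5 we describe the moduli space of a pair of pants by a family of potentials, and in Section 6 we prove Theorems \ref{I1} and \ref{I2}.

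\section{K\"ahler Potentials}

In this Section we set up the language of the embedding theorem. Fix $n\ge0$ and let $S=(\C^\times)^n$, with coordinates
$$
z_j=\exp(\rho_j/2+2\pi\I\,\phi_j),\qquad \rho\in\R^n,\quad \phi\in(\R/\Z)^n .
$$
We put $d^c=\frac{1}{4\pi\I}(\partial-\bar\partial)$, so that $d^c\rho_j=d\phi_j$. For $\Omega\subset\R^n$, the \emph{tube} $S(\Omega)\subset S$ is defined by $\rho\in\Omega$. The closed ball in $\R^n$ with center $v$ and radius $R$ is denoted by $\Ball(v,R)$.

\subsection{Leading Monomials}

For a non-zero Laurent polynomial $F$ on $S$, let $\nu(F)\in\Z^n$ be the lexicographically largest exponent occurring in $F$.

\begin{definition}
A subset of $\R^n$ is \emph{deep} if it has the form
$$
\{\rho\in\R^n \mid \langle y,\rho\rangle>c \text{ for all } y\in J\},
$$
where $c\in\R$ and $J\subset\Z^n$ is a finite set of lexicographically positive vectors.
\tria\end{definition}

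\begin{lemma}\label{deep}
\begin{enumerate}[label=(\alph*)]
\item Deep sets are convex and non-empty. A finite intersection of deep sets contains a deep set.
\item If $\Omega$ is deep and $R>0$, then $\{v\mid \Ball(v,R)\subset\Omega\}$ contains a deep set.
\item For every Laurent polynomial $F\ne0$ there is a deep set $\Omega$ such that the function $\log|F|^2-\langle\nu(F),\rho\rangle$ is bounded on $S(\Omega)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A deep set contains $(t^n,\dots,t^2,t)$ for large $t$. The rest of (a) is clear, and (b) follows by increasing $c$. The ratio of any other term of $F$ to the leading term is a multiple of $z^{-y}$ with $y$ lexicographically positive, and $|z^{-y}|=e^{-\langle y,\rho\rangle/2}$. Over a suitable deep set the absolute values of these ratios have sum at most $1/2$. This gives (c).
\end{proof}

\subsection{Dominated Collections}

Let $T_0$ be a compact torus with Lie algebra $\ttt_0$. We write its elements as $\exp\theta$.

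\begin{definition}
A \emph{family of K\"ahler potentials} is a pair $(Y,\varphi)$, where $Y\subset\ttt_0^*\times S$ is open and $\varphi:Y\to\R$ is a smooth function whose restriction $\varphi_a$ to each slice $Y_a=\{z\mid (a,z)\in Y\}$ is strictly plurisubharmonic. On $Y\times T_0$ we define
$$
\beta_\varphi=\langle a,d\theta\rangle+d^c\varphi,\qquad \omega_\varphi=d\beta_\varphi,
$$
where $d^c$ acts on the variables $z$ only.
\tria\end{definition}

In the top power of $\omega_\varphi$, all the differentials $d\theta$ come from the term $\langle da\wedge d\theta\rangle$, which then uses up all the differentials $da$. The remaining factor is $(dd^c\varphi_a)^n$. Hence $\omega_\varphi$ is symplectic. The action of $T_0$ by translations has moment map $a$.

\begin{definition}\label{dominated}
Consider a finite collection of triples $(a_j,k_j,F_j)$, where $a_j\in\ttt_0^*$, $k_j>0$, and $F_j$ is a non-zero Laurent polynomial. It is \emph{dominated} by $\varphi$ if the following holds. Whenever $p_j\ge0$, $\sum p_j=1$ and $a=\sum p_ja_j$, the function
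$$
e^{-\varphi_a}\prod_j|F_j|^{2p_j/k_j}
$$
vanishes at infinity on $Y_a$. That is, for each $\epsilon>0$ it is smaller than $\epsilon$ outside a compact subset of $Y_a$. The \emph{polytope} of the collection is the convex hull of the points $(a_j,\nu(F_j)/k_j)\in\ttt_0^*\times\R^n$.
\tria\end{definition}

\begin{example}
Let $T_0$ be trivial, $Y=S$, and $\varphi=\log\sum_{y\in J}|z^y|^2$, where the finite set $J\subset\Z^n$ affinely spans $\R^n$. The triple $(0,k,z^x)$ is dominated by $\varphi$ exactly when $x/k$ is an interior point of the convex hull of $J$.
\end{example}

\section{Action-Angle Coordinates from Potentials}

In this Section we prove the following criterion. Put $\T=T_0\times(\R/\Z)^n$, write $(a,x)$ for points of $\ttt_0^*\times\R^n$, and let $\pr(a,x)=a$. The standard symplectic form on $\ttt_0^*\times\R^n\times\T$ is $d\beta_{\rm st}$, where $\beta_{\rm st}=\langle a,d\theta\rangle+\langle x,d\phi\rangle$.

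\begin{theorem}\label{criterion}
Let $(Y,\varphi)$ be a family of K\"ahler potentials, and let $U\subset\ttt_0^*\times\R^n$ be non-empty, bounded, open and convex. Assume that:
\begin{enumerate}[label=(\alph*)]
\item every compact subset of $U$ lies in the polytope of a collection dominated by $\varphi$;
\item every point of $\pr(U)$ has a neighborhood $O$ such that $O\times\{F\ne0\}\subset Y$ for some Laurent polynomial $F\neq0$.
\end{enumerate}
Then there is a $T_0$-equivariant symplectic open embedding $U\times\T\to(Y\times T_0,\omega_\varphi)$ which preserves the coordinate $a$.
\end{theorem}

We keep these assumptions until the end of the Section.

\subsection{Model Potentials}

Choose a smooth function $g$ on $U$ which has positive definite Hessian and tends to $+\infty$ at $\partial U$. The Legendre transform of $y\mapsto\log\int_Ue^{\langle y,\cdot\rangle}$ is an example. For $a\in\pr(U)$ let $U_a\subset\R^n$ be the slice of $U$, and set
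$$
L_a(\rho)=\max_{x\in U_a}\big(\langle x,\rho\rangle-g(a,x)\big).
$$
This function is smooth in $(a,\rho)$, its Hessian in $\rho$ is positive definite, and $\nabla L_a:\R^n\to U_a$ is a diffeomorphism. For $(\tau,a)$ in the parameter space $\Pcal=(1,\infty)\times\pr(U)$, define
\begin{align*}
L_{\tau,a}(\rho)&=(1-\tau^{-1})\big(L_a(\rho)-L_a(0)\big)+\tau^{-1}\langle\nabla L_a(0),\rho\rangle,\\
U^\tau&=\{(a,\nabla L_{\tau,a}(\rho))\mid a\in\pr(U),\ |\rho|<\tau\}.
\end{align*}

\begin{lemma}\label{model}
\begin{enumerate}[label=(\alph*)]
\item If $(\tau,a)$ runs over a compact subset of $\Pcal$ and $\rho$ runs over $\R^n$, the points $(a,\nabla L_{\tau,a}(\rho))$ stay in a compact subset of $U$.
\item Every compact subset of $U$ lies in the open set $U^\tau$ for all large $\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
The points in (a) have the form $(1-\tau^{-1})y+\tau^{-1}(a,\nabla L_a(0))$ with $y\in\overline U$. Such points form a compact set, which lies in $U$ by convexity. The equation $x=\nabla L_{\tau,a}(\rho)$ means that $\nabla L_a(\rho)=(x-\tau^{-1}\nabla L_a(0))/(1-\tau^{-1})$. As $\tau\to\infty$, the right hand side tends to $x$ uniformly on compact subsets of $U$. So the solution $\rho$ exists and stays bounded, which proves (b).
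\end{proof}

\subsection{Extension of the Model Potentials}

We use the regularized maximum \cite[Lemma I.5.18]{De}. It is a smooth convex function of finitely many real variables, whose partial derivatives are non-negative and have sum $1$. A variable which is smaller than the maximum by at least $2$ may be omitted, and in one variable the function is the identity. In particular, the regularized maximum of smooth strictly plurisubharmonic functions is smooth and strictly plurisubharmonic. The next proof adapts the maximum construction of \cite[Section 4]{WN}.

\begin{lemma}\label{extension}
Every point of $\Pcal$ has a neighborhood $\Pcal'$ for which there is a deep set $V$ with the following property. If $(\tau,a)\in\Pcal'$ and $v\in V$, then the tube $S(\Ball(v,\tau+1))$ lies in $Y_a$. Moreover, there is $u\in C_c^\infty(Y_a)$ such that $\varphi_a+u$ is strictly plurisubharmonic on $Y_a$ and differs from $L_{\tau,a}(\rho-v)$ by a constant on this tube.
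\end{lemma}

\begin{proof}
Take a compact neighborhood $\Pcal'$ on which $\tau\le\tau_1$ and $a\in O$, with $O$ and $F$ as in assumption (b). By Lemma \ref{model}(a) and assumption (a), there are $\delta>0$ and a dominated collection $(a_j,k_j,F_j)$ whose polytope $\Pi$ contains the closed $\delta$-neighborhood of each point $(a,\nabla L_{\tau,a}(\rho))$, for $(\tau,a)\in\Pcal'$ and $\rho\in\R^n$. Put
$$
\ell_j=k_j^{-1}\log|F_j|^2,\qquad x_j=\nu(F_j)/k_j,\qquad M=2\max_j|x_j| .
$$
Let $h_a(\rho)=\max_{x\in\Pi_a}\langle x,\rho\rangle$ be the support function of the slice $\Pi_a$. Since $L_{\tau,a}(0)=0$, the mean value theorem gives
\begin{equation}\label{support}
\delta|\rho|\le h_a(\rho)-L_{\tau,a}(\rho)\le M|\rho| .
\end{equation}
By Lemma \ref{deep} there are a deep set $\Omega$ and a constant $c$ such that $F\ne0$ and $|\ell_j-\langle x_j,\rho\rangle|\le c$ on $S(\Omega)$. Set $C=M(\tau_1+1)+c+4$, and choose $R>\tau_1+2$ with $\delta(R-1)\ge C+c+4$. Let $V$ be a deep set such that $\Ball(v,R)\subset\Omega$ for all $v\in V$.

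Now fix $(\tau,a)\in\Pcal'$ and $v\in V$. The tube $X=S(\Ball(v,R))$ is a compact subset of $Y_a$. Let $p^1,\dots,p^s$ be the vertices of the polytope
$$
\Big\{p\ \Big|\ p_j\ge0,\ \sum p_j=1,\ \sum p_ja_j=a\Big\},
$$
and put $\ell^i=\sum_jp^i_j\ell_j$ and $x^i=\sum_jp^i_jx_j$. The slice $\Pi_a$ is the convex hull of the $x^i$. For $0<\epsilon<1$ define
$$
\psi_i=(1-\epsilon)\ell^i+\epsilon\varphi_a-\langle x^i,v\rangle,\qquad i=1,\dots,s .
$$
These are continuous maps $Y_a\to[-\infty,\infty)$, smooth and strictly plurisubharmonic where they are finite. By domination, $\psi_i-\varphi_a\to-\infty$ at infinity of $Y_a$. Choose $\epsilon$ so small that $\epsilon|\varphi_a-\ell^i|\le1$ on $X$. Then
\begin{equation}\label{approx}
\big|\max_{i\ge1}\psi_i-h_a(\rho-v)\big|\le c+1\quad\text{on }X .
\end{equation}
Put $\psi_0=L_{\tau,a}(\rho-v)+C$, which is strictly plurisubharmonic. By \eqref{support} and \eqref{approx},
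\begin{align}
\max_{i\ge1}\psi_i&\le\psi_0-3\qquad\text{if }|\rho-v|\le\tau+1,\label{inner}\\
\max_{i\ge1}\psi_i&\ge\psi_0+3\qquad\text{if }R-1\le|\rho-v|\le R.\label{outer}
\end{align}
Finally, let $\psi_{-1}=\varphi_a-C'$, with $C'$ so large that $\psi_{-1}\le\psi_0-3$ on $X$.

Define $\Psi$ on $Y_a$ as the regularized maximum of $\psi_{-1},\psi_0,\psi_1,\dots,\psi_s$ where $|\rho-v|<R$, and of $\psi_{-1},\psi_1,\dots,\psi_s$ where $|\rho-v|>R-1$. The two definitions agree by \eqref{outer}. Near a point where $\psi_i=-\infty$, this entry may be omitted. Hence $\Psi$ is smooth and strictly plurisubharmonic. It equals $\psi_0$ on $S(\Ball(v,\tau+1))$ by \eqref{inner}, and it equals $\psi_{-1}$ outside a compact subset of $Y_a$. So $u=\Psi-\psi_{-1}$ has the required properties.
\end{proof}

The conditions on $v$ are convex. Once $v$ is fixed, so are the conditions on $u$. We can therefore choose both smoothly.

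\begin{prop}\label{family}
There are a smooth map $v:\Pcal\to\R^n$ and functions $u_{\tau,a}\in C_c^\infty(Y_a)$, smooth in $(\tau,a,z)$, such that:
\begin{enumerate}[label=(\alph*)]
\item locally on $\Pcal$, the supports of the $u_{\tau,a}$ lie in one compact set which is contained in all the corresponding $Y_a$;
\item $\varphi_a+u_{\tau,a}$ is strictly plurisubharmonic;
\item the tube $S(\Ball(v(\tau,a),\tau))$ lies in $Y_a$, and on it $\varphi_a+u_{\tau,a}$ differs from $L_{\tau,a}(\rho-v(\tau,a))$ by a constant.
\end{enumerate}
\end{prop}

\begin{proof}
Take a locally finite cover of $\Pcal$ by relatively compact open sets $\Pcal_i$, with deep sets $V_i$ as in Lemma \ref{extension}, and a subordinate partition of unity $\chi_i$. Each $\Pcal_i$ meets only finitely many $\Pcal_j$. By Lemma \ref{deep}(a) there is a point $v_i$ lying in $V_j$ for all these $j$. Put $v=\sum\chi_iv_i$. By convexity, $v(\Pcal_j)\subset V_j$ for every $j$.

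Fix $(\tau_0,a_0)\in\Pcal$ and let $v_0=v(\tau_0,a_0)$. Lemma \ref{extension} gives $u_0$ and a constant $c_0$ such that $\varphi_{a_0}+u_0=L_{\tau_0,a_0}(\rho-v_0)+c_0$ for $|\rho-v_0|\le\tau_0+1$. Let $\chi$ be a smooth function supported in this tube and equal to $1$ for $|\rho-v_0|\le\tau_0+\frac12$. For $(\tau,a)$ near $(\tau_0,a_0)$ set
$$
u_{\tau,a}=u_0+\chi\cdot\big(L_{\tau,a}(\rho-v(\tau,a))+c_0-\varphi_a-u_0\big).
$$
Property (a) holds because $Y$ is open, and (c) holds by construction. The second summand tends to $0$ in the $C^2$-norm as $(\tau,a)\to(\tau_0,a_0)$, which gives (b). A partition of unity on $\Pcal$ glues these local solutions.
\end{proof}

\subsection{Proof of Theorem \ref{criterion}}

We may assume that $Y\subset\pr(U)\times S$.

{\em Step 1.} Fix $\tau$, write $u_\tau(a,z)=u_{\tau,a}(z)$, and let $\beta_s=\beta_{\varphi+su_\tau}$ for $0\le s\le1$. All the forms $d\beta_s$ are symplectic. Define a $T_0$-invariant vector field $X_s$ by $\iota_{X_s}d\beta_s=-d^cu_\tau$. Evaluating this equation on $\ttt_0$ gives $da(X_s)=0$. On each level set of $a$ the fields $X_s$ are supported in a fixed compact set, so their flow exists up to $s=1$. By Moser's computation, the time one map $m_\tau$ satisfies
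$$
m_\tau^*\,\beta_{\varphi+u_\tau}=\beta_\varphi+d(\text{a $T_0$-invariant function}).
$$
The map $m_\tau$ is equivariant and preserves $a$. Both $m_\tau$ and the function depend smoothly on $\tau$.

{\em Step 2.} Define an open embedding $j_\tau:U^\tau\times\T\to Y\times T_0$ by keeping $a,\theta,\phi$ and solving $x=\nabla L_{\tau,a}(\rho-v(\tau,a))$ for $\rho$. By Proposition \ref{family}(c), we have $j_\tau^*\beta_{\varphi+u_\tau}=\beta_{\rm st}$. So $e_\tau=m_\tau^{-1}\circ j_\tau$ is a smooth family of equivariant open embeddings preserving $a$, with
$$
e_\tau^*\beta_\varphi=\beta_{\rm st}+d\sigma_\tau
$$
for a smooth family of $T_0$-invariant functions $\sigma_\tau$. Differentiating in $\tau$ we get
$$
\omega_\varphi(\dot e_\tau,de_\tau(\cdot))=-dH_\tau,\qquad H_\tau=\beta_\varphi(\dot e_\tau)-\dot\sigma_\tau .
$$
Thus the family $e_\tau$ is generated by $T_0$-invariant Hamiltonians.

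{\em Step 3.} We pass to the limit by the extension of isotopies, as in \cite{PV}. Let $U_1\Subset U_2\Subset\cdots$ be an exhaustion of $U$ by open sets. By Lemma \ref{model}(b) there are $\tau_1<\tau_2<\cdots$ with $U_{l+1}\subset U^\tau$ for all $\tau\ge\tau_l$. For $\tau\in[\tau_l,\tau_{l+1}]$, multiply $H_\tau$ by a function of $(a,x)$ which equals $1$ on $U_l$ and has compact support in $U_{l+1}$. Transport the product by $e_\tau$ and extend it by zero. Its flow from time $\tau_l$ to time $\tau_{l+1}$ is an equivariant symplectomorphism $\gamma_l$ of $Y\times T_0$, which preserves $a$ and satisfies $\gamma_l\circ e_{\tau_l}=e_{\tau_{l+1}}$ on $U_l\times\T$. Hence the embeddings
$$
\gamma_1^{-1}\circ\cdots\circ\gamma_{l-1}^{-1}\circ e_{\tau_l}:\ U_l\times\T\to Y\times T_0
$$
extend one another. Their union is the required embedding. \qed

\section{Conformal Blocks and the Body $\Delta$}

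In this Section we choose a toric chart on the space of triples of flags. The leading monomials of conformal blocks in this chart define $\Delta$.

\subsection{Simple Groups}

Let $K$ be a compact, simple, simply connected Lie group with Lie algebra $\kkk$, center $Z$, and maximal torus $T$. Let $G$ and $H$ be the complexifications of $K$ and $T$, and let $B=HN$ be a Borel subgroup, with Lie algebra $\mathfrak b$. We denote the weight and root lattices by $P$ and $Q$, the simple roots and fundamental weights by $\alpha_i$ and $\omega_i$ for $1\le i\le r$, and the highest root by $\alpha_0$. Let $w_0$ be the longest element of the Weyl group $W$, with a lift $\overline w_0\in K$, and put $a^*=-w_0a$.

Our convention for characters is $\exp(\xi)^\lambda=e^{2\pi\I\langle\lambda,\xi\rangle}$. We identify $\ttt$ with $\ttt^*$ by the invariant inner product on $\kkk$ for which $\langle\alpha_0,\alpha_0\rangle=2$, and we extend this product complex bilinearly. The open alcove is
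$$
\Alc=\{a\in\ttt\mid \langle\alpha_i,a\rangle>0\ \text{ for } 1\le i\le r,\ \ \langle\alpha_0,a\rangle<1\}.
$$
From now on $m=\dim N$, $n=m-r$, and $T_0=T^3/Z$ with $Z$ embedded diagonally. The character lattice of $\T=T_0\times(\R/\Z)^n$ is
$$
\Lambda=\{\lambda\in P^3\mid\lambda_1+\lambda_2+\lambda_3\in Q\}\times\Z^n .
$$

\subsection{A Toric Chart on Triples of Flags}

Fix a reduced word $(i_1,\dots,i_m)$ for $w_0$, and let $e_i(t)=\exp(tE_i)$ be the simple root subgroups. The map
\begin{equation}\label{factor}
(t_1,\dots,t_m)\mapsto e_{i_1}(t_1)\cdots e_{i_m}(t_m)
\end{equation}
is an open embedding of $(\C^\times)^m$ into $N$. Set $t_l=1$ whenever $l$ is the last occurrence of its letter. Call the other variables $z_1,\dots,z_n$, in their order, and call the resulting product $u(z)$. Conjugation by $h\in H$ multiplies $t_l$ by $h^{\alpha_{i_l}}$, so $S$ is a slice for the free action of $H/Z$ on $(\C^\times)^m$. The group $G$ acts transitively on pairs of opposite flags, with stabilizer $H$. It follows that
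\begin{equation}\label{chart}
(g,h,z)\mapsto\big(g\overline w_0h_1N,\ gh_2N,\ g\,u(z)\overline w_0h_3N\big)
\end{equation}
is an open embedding of $(G\times H^3)/Z\times S$ into $(G/N)^3$. We call its quotient $(H^3/Z)\times S$ by $G$ the \emph{toric chart}.

Consider the algebra
$$
\Rcal=\C[(G/N)^3]^G=\bigoplus_\lambda\Rcal_\lambda,\qquad \Rcal_\lambda=\Hom_G(V_{\lambda_1}\otimes V_{\lambda_2}\otimes V_{\lambda_3},\C).
$$
On the toric chart, a non-zero $f\in\Rcal_\lambda$ has the form $h^\lambda F(z)$ for a polynomial $F$. We put $\nu(f)=(\lambda,\nu(F))\in\Lambda$.

\begin{lemma}\label{f0}
There is a homogeneous $f_0\in\Rcal$ whose zero set is the complement of the image of \eqref{chart}. The values of $\nu$ generate $\Lambda$.
\end{lemma}

\begin{proof}
The preimage in $G^3$ of the image of \eqref{chart} is affine, so its complement is a hypersurface. The ring $\C[G^3]$ is factorial and its units are constant. Hence this hypersurface has an equation $f_0$ which is an eigenvector of $G\times B^3$. Every character $h^\lambda z^x$ of the toric chart equals $f/f_0^l$ for some homogeneous $f\in\Rcal$ and some $l$.
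\end{proof}

The next statement is due to Berenstein and Zelevinsky \cite{BZ}. For its formulation in terms of valuations, see \cite{Ka1,Ma2}.

\begin{prop}\label{BZcone}
The set of values of $\nu$ is $\Ccal\cap\Lambda$, where $\Ccal\subset\ttt^3\times\R^n$ is a rational polyhedral cone. The projection $\Ccal\to\ttt^3$ is proper.
\end{prop}

\begin{proof}
Restrict $f\in\Rcal_\lambda$ to the triples $(\overline w_0,1,u\overline w_0)$ with $u\in N$. This identifies $\Rcal_\lambda$ with the space of functions on $N$ of weight $\kappa=\lambda_1^*+\lambda_3^*-\lambda_2$ which are killed, for all $i$, by $E_i^{\langle\lambda_1^*,\alpha_i^\vee\rangle+1}$ acting on the left and by $E_i^{\langle\lambda_3^*,\alpha_i^\vee\rangle+1}$ acting on the right. This space is spanned by a part of the dual canonical basis. The leading exponent of a basis element in the coordinates \eqref{factor} is its string. By \cite[Theorem 2.3]{BZ} and its proof, the strings which occur are the integer solutions $y$ of $\sum y_l\alpha_{i_l}=\kappa$ and of finitely many homogeneous linear inequalities in $(\lambda,y)$.

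The equation determines the entry of $y$ at a last occurrence from the earlier entries. So omitting these entries preserves the lexicographic order, and identifies the integer solutions of the equation with the points of $\Lambda$ over $\lambda$. The projection is proper because $y_l\ge0$.
\end{proof}

\subsection{The Level Filtration}

Fix distinct points $q_1,q_2,q_3\in\PP^1$. Let $\Bun$ be the stack of $G$-bundles $E$ on $\PP^1$ with reductions to $N$ at these points. It is smooth and irreducible. The trivial bundles form the open substack $G\backslash(G/N)^3$. Let $\Lcal$ be the pullback to $\Bun$ of the positive generator of the Picard group of the stack of $G$-bundles, and let $h^\vee$ be the dual Coxeter number. We use the following known facts.

\begin{theorem}[\cite{KNR,Fa,LS,Be}]\label{blocks}
\begin{enumerate}[label=(\alph*)]
\item $\Lcal^{2h^\vee}$ is the determinant line bundle of $\ad E\otimes\mathcal O(-1)$. Its canonical section is $\sigma^{2h^\vee}$, where $\sigma$ is a section of $\Lcal$ which vanishes exactly on the non-trivial bundles.
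\item The part of weight $\lambda$ in $H^0(\Bun,\Lcal^k)$ vanishes unless all $\lambda_j$ are dominant with $\langle\alpha_0,\lambda_j\rangle\le k$. In that case it is the space of conformal blocks of level $k$, and its dimension is given by the Verlinde formula. This dimension equals $\dim\Rcal_\lambda$ if $\langle\alpha_0,\lambda_1+\lambda_2+\lambda_3\rangle\le2k$.
\end{enumerate}
\end{theorem}

\begin{definition}
Let $\Rcal^k_\lambda$ be the space of those $f\in\Rcal_\lambda$ for which $f\sigma^k$ extends to a section of $\Lcal^k$ on $\Bun$. Let $\Lambda(k)$ be the set of all $\nu(f)$ with $0\ne f\in\Rcal^k_\lambda$ for some $\lambda$. Define
$$
\Delta=\overline{\bigcup\nolimits_{k\ge1}\tfrac1k\,\Lambda(k)},\qquad \Hcal=\pr(\Delta^\circ)\subset\ttt^3,
$$
where $\Delta^\circ$ is the interior of $\Delta$.
\tria\end{definition}

Since $\Lambda(k)+\Lambda(l)\subset\Lambda(k+l)$, the set $\Delta$ is convex. Proposition \ref{BZcone} and Theorem \ref{blocks}(b) give
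\begin{equation}\label{sandwich}
\Ccal\cap\{\langle\alpha_0,a_1+a_2+a_3\rangle\le2\}\ \subset\ \Delta\ \subset\ \Ccal\cap\{\max\nolimits_j\langle\alpha_0,a_j\rangle\le1\}.
\end{equation}
So $\Delta$ is compact and $\Hcal\subset\Alc^3$. By Lemma \ref{f0}, the interior of $\Delta$ is non-empty.

\begin{example}
Let $K={\rm SU}(2)$. Then $S$ is a point and $\Ccal$ is given by the triangle inequalities. By the fusion rules, the first inclusion in \eqref{sandwich} is an equality. In the coordinates $\langle\alpha_0,a_j\rangle$ we recover \eqref{JW}.
\end{example}

\begin{lemma}\label{count}
Let $a\in\ttt^3$ be rational, and let $k\to\infty$ through sufficiently divisible integers. If $a\in\Hcal$, then $k^{-n}\dim\Rcal^k_{ka}\to\vol\Delta_a>0$. If $a\notin\overline\Hcal$, then $\Rcal^k_{ka}=0$.
\end{lemma}

\begin{proof}
The dimension of $\Rcal^k_{ka}$ is the number of points of $\Lambda(k)$ over $ka$, and these points lie in $k\Delta$. This gives the second claim and the upper bound in the first. The semigroup $\{(k,\xi)\mid\xi\in\Lambda(k)\}$ contains $(1,0)$, so it generates $\Z\times\Lambda$ by Lemma \ref{f0}. By \cite[Theorem 1.6]{KK}, for every compact $X\subset\Delta^\circ$ we then have
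\begin{equation}\label{khov}
kX\cap\Lambda\subset\Lambda(k)\qquad\text{for all large }k .
\end{equation}
This gives the lower bound.
\end{proof}

\section{Potentials on Moduli Spaces of Flat Connections}

In this Section we show that an open subset of the moduli space of a pair of pants is given by a family of K\"ahler potentials. We then check the assumptions of Theorem \ref{criterion} for $U=\Delta^\circ$.

\subsection{Moduli Spaces}\label{modulisection}

Let $\Sigma$ be a compact connected oriented surface of genus $g$ with $b$ boundary circles, where $2g-2+b>0$. Fix a collar of each circle, with an angular coordinate $\vartheta\in\R/\Z$ running against the boundary orientation. A gauge transformation $\gamma$ acts on connections on $\Sigma\times K$ by $A\mapsto\gamma^{-1}A\gamma+\gamma^{-1}d\gamma$.

If $b>0$, let $\Ncal(\Sigma)$ be the space of flat connections which equal $a_j\,d\vartheta$ on the $j$-th collar for some $a_j\in\Alc$, modulo gauge transformations which equal $1$ on the collars. If $b=0$, let $\Ncal(\Sigma)$ be the space of gauge classes of flat connections with stabilizer $Z$. In both cases $\Ncal(\Sigma)$ is a connected real analytic manifold of dimension $(2g-2+b)\dim K+br$, with symplectic form
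\begin{equation}\label{ABform}
\omega(v,v')=\int\langle v\wedge v'\rangle .
\end{equation}
The torus $T^b$ acts by gauge transformations which are constant on the collars. Its moment map $\mu=(a_1,\dots,a_b):\Ncal(\Sigma)\to\Alc^b$ is proper, and we put $\Mcal(\Sigma,a)=\mu^{-1}(a)/T^b$. For these facts see \cite{AB,Je,MW,Ra}.

For a pair of pants we write $\Ncal$ and $\Mcal(a)$. Then $\dim\Ncal=6r+2n$, and the action of $T^3$ factors through $T_0$.

\begin{definition}
A triple $a\in\Alc^3$ is \emph{generic} if $\sum_{j}\langle w_j\omega_i,a_j\rangle\notin\Z$ for all $i$ and all $w_1,w_2,w_3\in W$.
\tria\end{definition}

If a point of $\mu^{-1}(a)$ has a stabilizer of positive dimension, its holonomy is conjugate into the Levi subgroup on which some $\omega_i$ is a character. Applying this character to the product of the boundary holonomies shows that $a$ is not generic. So generic triples are regular values of $\mu$, and for them $\Mcal(a)$ is a compact symplectic orbifold of dimension $2n$, possibly empty. Its Riemann-Roch numbers are given by the Verlinde formula \cite{BL}, \cite[Theorem 2.4]{AMW}. We need only the leading term.

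\begin{theorem}[\cite{BL,AMW}]\label{volume}
If $a\in\Alc^3$ is generic and rational, then
$$
\int_{\Mcal(a)}\frac{\omega^n}{n!}=\lim k^{-n}\dim\Rcal^k_{ka},
$$
where $k\to\infty$ through sufficiently divisible integers.
\end{theorem}

\subsection{Parabolic Bundles and the Determinant}

Realize the pair of pants as the complement in $\PP^1$ of three discs $D_j\ni q_j$. Near $D_j$ we use a holomorphic coordinate $w=te^{2\pi\I\vartheta}$ in which $q_j=0$ and $D_j=\{t<1\}$. Fix a smooth function $\chi(t)$ which equals $0$ near $t=0$ and $1$ near $t=1$. We extend each connection representing a point of $\Ncal$ to a smooth connection on $\PP^1$ by
\begin{equation}\label{smear}
A=\chi(t)\,a_j\,d\vartheta\qquad\text{on }D_j .
\end{equation}

Let $\Acal$ be the space of all smooth connections on $\PP^1\times K$. It carries the form \eqref{ABform} and the complex structure $v\mapsto *v$, for which $(*v)^{0,1}=\I\,v^{0,1}$. The extension \eqref{smear} preserves $\omega$, since $d\vartheta\wedge d\vartheta=0$. Each $A\in\Acal$ defines a holomorphic $G$-bundle $E_A$. The constant section of $\PP^1\times G$ frames it at the points $q_j$, and this gives a holomorphic map $\Acal\to\Bun$. In particular $E_A$ is a parabolic bundle, that is, it has reductions to $B$ at the $q_j$.

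For $s>0$ write $s^a=\exp\big(\frac{\log s}{2\pi\I}\,a\big)\in H$. For the connection \eqref{smear}, a holomorphic frame on $D_j$ is
\begin{equation}\label{frame}
\varsigma(t)^{a_j},\qquad \varsigma(t)=\exp\int_1^t\chi(s)\,\frac{ds}{s}.
\end{equation}
Since $\varsigma(t)=t$ near $t=1$, the bundle $E_A$ is the extension of the flat bundle by the frames $t^{a_j}$. So it is the parabolic bundle usually attached to a flat connection.

A reduction of a parabolic bundle to the maximal parabolic subgroup with character $\omega_i$ has a parabolic degree
\begin{equation}\label{pardeg}
\deg+\sum_j\langle w_j\omega_i,a_j\rangle,
\end{equation}
where $\deg\in\Z$ and the relative positions $w_j\in W$ do not depend on $a$. The bundle is \emph{$a$-semistable} if all these degrees are $\le0$, and \emph{$a$-stable} if they are all $<0$.

\begin{theorem}[\cite{MS,TW,BGM}]\label{MS}
Let $a\in\Alc^3$. Then $a$-semistability is a Zariski open condition. The bundles $E_A$ with $A\in\mu^{-1}(a)$ are $a$-semistable, and every $a$-stable bundle is of this form. Distinct points of $\Mcal(a)$ give non-isomorphic parabolic bundles.
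\end{theorem}

By Theorem \ref{blocks}(a), the pullback of $\Lcal^{2h^\vee}$ to $\Acal$ is a determinant line bundle in the sense of Quillen. Taking a root of Quillen's metric gives the following.

\begin{theorem}[\cite{Qu}]\label{quillen}
The pullback of $\Lcal$ to $\Acal$ has a smooth gauge invariant Hermitian metric with Chern form $\omega$.
\end{theorem}

Let $\Acal_{\rm triv}\subset\Acal$ be the open set where $E_A$ is trivial. On it the function
$$
\Phi=-\log\|\sigma\|^2
$$
is gauge invariant and satisfies $dd^c\Phi=\omega$. Each $A\in\Acal_{\rm triv}$ has $A^{0,1}=g_A^{-1}\bar\partial g_A$ for a map $g_A:\PP^1\to G$, unique up to a constant left factor. The image of $A$ in $\Bun$ is the $G$-orbit of the triple $(g_A(q_j)N)$. Every tangent vector $v$ at $A$ satisfies $v^{0,1}=\bar\partial_A\xi$, where $\xi=g_A^{-1}\dot g_A$. The set $\Acal_{\rm triv}$ is connected because $\pi_2(G)=0$.

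\begin{lemma}\label{anomaly}
If $A\in\Acal_{\rm triv}$ has curvature $F_A$ and $v^{0,1}=\bar\partial_A\xi$, then
$$
\partial\Phi(v)=2\pi\I\int_{\PP^1}\langle F_A,\xi\rangle .
$$
\end{lemma}

\begin{proof}
Both sides are complex linear in $\xi$, so we may assume that $\xi$ is $\kkk$-valued and $v=d_A\xi$. Then $d\Phi(v)=0$, and hence $\partial\Phi(v)=2\pi\I\,d^c\Phi(v)$. Since $d^c\Phi$ is an invariant primitive of $\omega$, the function $d^c\Phi(d_A\xi)$ has differential $-\omega(d_A\xi,\cdot)$. By Stokes' theorem, so does $\int\langle F_A,\xi\rangle$. Their difference is therefore independent of $A$. It is a gauge invariant linear function of $\xi$, and it vanishes because $C^\infty(\PP^1,\kkk)$ is spanned by commutators.
\end{proof}

\subsection{The Family of Potentials}

Let $\Acal^\circ\subset\Acal_{\rm triv}$ and $\Ncal^\circ\subset\Ncal$ be the preimages of the toric chart. The coordinates $(h,z)$ are holomorphic on $\Acal^\circ$, and they descend to $\Ncal^\circ$. The torus $T_0$ fixes $z$ and acts on $h$ by translation. Write
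$$
h=\exp(\theta+\I\,y),\qquad \exp\theta\in T_0,\quad y\in\ttt^3 .
$$

Fix a connection $A$ representing a point of $\Ncal^\circ$, with labels $a$. Let $A'$ be the flat connection on $\PP^1\setminus\{q_1,q_2,q_3\}$ obtained by replacing $\chi$ with $1$ in \eqref{smear}. Let $\Vcal$ be the space of $\kkk$-valued $1$-forms which vanish on the discs and the collars. It is preserved by $*$. Vectors in $\ker d\mu$ are represented by $d_A$-closed elements of $\Vcal$.

\begin{lemma}\label{vertical}
Let $v\in\Vcal$ and $dz(v)=0$. Then:
\begin{enumerate}[label=(\alph*)]
\item $\partial\Phi(v)=2\pi\I\,\langle a,h^{-1}dh(v)\rangle$.
\item $v=d_{A'}\zeta_1+*d_{A'}\zeta_2$, where $\zeta_1,\zeta_2$ are bounded $\kkk$-valued functions on $\PP^1\setminus\{q_1,q_2,q_3\}$. Near each $q_j$, the coefficients of $d_{A'}\zeta_1$ and $d_{A'}\zeta_2$ in the coordinates $(\log t,\vartheta)$ are $O(t^\epsilon)$ for some $\epsilon>0$.
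\end{enumerate}
\end{lemma}

\begin{proof}
Write $v^{0,1}=\bar\partial_A\xi$. Since $dz(v)=0$, the triple of flags $(g_A(q_j)B)$ moves along its $G$-orbit. After subtracting from $\xi$ a holomorphic section $\Ad(g_A^{-1})\xi_0$ with $\xi_0$ constant, we may assume that $\xi(q_j)\in\mathfrak b$ for all $j$. Then the $j$-th component of $h^{-1}dh(v)$ is the Cartan component of $\xi(q_j)$. On $D_j$ we have $\bar\partial_A\xi=0$, so by \eqref{frame}
$$
\xi=\Ad(\varsigma(t)^{a_j})\,\xi_j(w),\qquad \xi_j\text{ holomorphic},\quad \xi_j(0)\in\mathfrak b .
$$

(a) The function $\langle a_j,\xi\rangle=\langle a_j,\xi_j\rangle$ is holomorphic on $D_j$. The curvature of $A$ is $a_j\,d\chi\wedge d\vartheta$ on $D_j$, and it vanishes outside the discs. The mean value property gives $\int\langle F_A,\xi\rangle=\sum_j\langle a_j,\xi(q_j)\rangle$. Now apply Lemma \ref{anomaly}.

(b) Let $\zeta=\xi$ outside the discs, and $\zeta=\Ad(t^{a_j})\xi_j(w)$ on $D_j\setminus\{q_j\}$. Then $\zeta$ is smooth and $\bar\partial_{A'}\zeta=v^{0,1}$. Writing $\zeta=\zeta_1+\I\,\zeta_2$ gives the formula for $v$. The component of $\zeta$ along a root $\alpha$ is $t^{\langle\alpha,a_j\rangle}\xi_{j,\alpha}(w)$. For $\alpha>0$ the exponent is positive. For $\alpha<0$ it is larger than $-1$, and $\xi_{j,\alpha}(0)=0$. The Cartan component is holomorphic and commutes with $a_j$. The estimates follow.
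\end{proof}

\begin{lemma}\label{positive}
Let $v,v'\in\Vcal$ be $d_A$-closed, with $dz(v')=\I\,dz(v)$. Then $\omega(v,v')\ge0$, and equality implies that $v$ is tangent to the $T^3$-orbit.
\end{lemma}

\begin{proof}
Apply Lemma \ref{vertical}(b) to $v'-*v$, and put $\eta=v+d_{A'}\zeta_2$. Then $*\eta=v'-d_{A'}\zeta_1$. The forms $v,v'$ are $d_{A'}$-closed and compactly supported, and $A'$ is flat. By Stokes' theorem,
$$
\int\langle\eta\wedge*\eta\rangle=\int\big\langle(v+d_{A'}\zeta_2)\wedge(v'-d_{A'}\zeta_1)\big\rangle=\omega(v,v').
$$
The boundary terms at the $q_j$ vanish by the estimates in Lemma \ref{vertical}(b). If $\omega(v,v')=0$, then $v=-d_{A'}\zeta_2$. So $\zeta_2$ is parallel on each collar. As $a_j\in\Alc$, it is a constant element of $\ttt$ there.
\end{proof}

\begin{prop}\label{normalform}
The map $(\mu,z)$ identifies $\Ncal^\circ/T_0$ with an open set $Y\subset\Alc^3\times S$. The function
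\begin{equation}\label{phi}
\varphi=\Phi+4\pi\langle a,y\rangle
\end{equation}
is a family of K\"ahler potentials on $Y$, and there is a $T_0$-equivariant symplectomorphism $(\Ncal^\circ,\omega)\cong(Y\times T_0,\omega_\varphi)$ over $Y$.
\end{prop}

\begin{proof}
Consider the equivariant map $(\mu,z,\exp\theta):\Ncal^\circ\to\Alc^3\times S\times T_0$. It is injective by Theorem \ref{MS}. By Lemma \ref{positive} with $v'=0$, a vector killed by $d\mu$ and $dz$ is tangent to the orbit, so the map is an immersion. Both sides have dimension $6r+2n$. Hence it is a diffeomorphism onto $Y\times T_0$, with $Y$ open. The function \eqref{phi} is $T_0$-invariant, so it is defined on $Y$.

Fix $A$ as above. By Lemma \ref{vertical}(a), the complex linear form
$$
\varpi=\partial\Phi-2\pi\I\,\langle a,h^{-1}dh\rangle
$$
restricts on $\Vcal$ to a linear combination $\sum c_l\,dz_l$. On $\ker d\mu$ we have
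$$
2\operatorname{Re}\varpi=d\Phi+4\pi\langle a,dy\rangle=d\varphi_a,\qquad
\frac1{2\pi}\operatorname{Im}\varpi=d^c\Phi-\langle a,d\theta\rangle .
$$
The first equality gives $c_l=\partial\varphi_a/\partial z_l$. The second then says that
\begin{equation}\label{levelwise}
d^c\Phi=\langle a,d\theta\rangle+d^c\varphi\qquad\text{on }\ker d\mu .
\end{equation}
By Lemma \ref{anomaly}, the form $d^c\Phi$ vanishes on infinitesimal gauge transformations which are zero on the discs. So it descends to a $T_0$-invariant primitive $\beta$ of $\omega$ on $\Ncal^\circ$. By \eqref{levelwise} there is a smooth map $c:Y\to\ttt^3$ with
$$
\beta=\langle a,d\theta\rangle+d^c\varphi+\langle c,da\rangle=\langle a,d(\theta-c)\rangle+d^c\varphi+d\langle a,c\rangle .
$$
After replacing $\theta$ by $\theta-c$ we get $\omega=\omega_\varphi$. The reduced form on $Y_a$ is $dd^c\varphi_a$, and it is positive by Lemma \ref{positive}.
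\end{proof}

\begin{remark}
For parabolic vector bundles with fixed weights, Meneses and Takhtajan \cite{MT} obtained a K\"ahler potential from a regularized Wess-Zumino-Novikov-Witten action. The extension \eqref{smear} avoids regularization. It also makes the norm of a conformal block a continuous function on all of $\Ncal$, including the reducible connections. This is what we use next.
\end{remark}

\subsection{Domination of Conformal Blocks}

\begin{prop}\label{hypotheses}
The family $(Y,\varphi)$ and the set $U=\Delta^\circ$ satisfy assumptions (a) and (b) of Theorem \ref{criterion}.
\end{prop}

\begin{proof}
(a) Let $f_0\in\Rcal_{\lambda^0}$ be as in Lemma \ref{f0}, and choose $k_0$ such that $f_0\in\Rcal_{\lambda^0}^{k_0-1}$. The section $f_0\sigma^{k_0}$ vanishes at every point of $\Bun$ outside the toric chart.

A compact set $X\subset\Delta^\circ$ lies in the interior of the convex hull of finitely many points $\nu(f_j)/k_j$, with $f_j\in\Rcal^{k_j}_{\lambda^j}$. This remains true if we replace $(f_j,k_j)$ by $(f_j^lf_0,\,lk_j+k_0)$ with $l$ large. So we may assume that all the sections $s_j=f_j\sigma^{k_j}$ vanish outside the toric chart. Write $f_j=h^{\lambda^j}F_j(z)$. The polytope of the collection $(\lambda^j/k_j,k_j,F_j)$ contains $X$, and we claim that this collection is dominated.

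Let $p_j\ge0$, $\sum p_j=1$, and $a=\sum p_j\lambda^j/k_j$. We may assume that $Y_a\ne\emptyset$. Since $\log|h^\lambda|^2=-4\pi\langle\lambda,y\rangle$, on $\mu^{-1}(a)\cap\Ncal^\circ$ we have
$$
\prod_j\|s_j\|^{2p_j/k_j}=e^{-\Phi-4\pi\langle a,y\rangle}\prod_j|F_j|^{2p_j/k_j}=e^{-\varphi_a}\prod_j|F_j|^{2p_j/k_j}.
$$
By Theorem \ref{quillen}, the left hand side is a continuous function on the compact space $\Mcal(a)$. It is zero outside the open subset $Y_a$. Hence it vanishes at infinity on $Y_a$.

(b) Given a point of $\Hcal$, choose finitely many generic rational points $a^l\in\Hcal$ such that the interior $O$ of their convex hull contains it. By Lemma \ref{count} and Theorem \ref{volume}, each $\Mcal(a^l)$ is non-empty. By Theorem \ref{MS}, the $a^l$-semistable bundles form a non-empty open substack of the irreducible stack of parabolic bundles. So there is a Laurent polynomial $F\neq0$ such that the parabolic bundle given by $z\in S$ is $a^l$-semistable for all $l$ whenever $F(z)\ne0$.

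For such $z$, each parabolic degree \eqref{pardeg} is a non-constant affine function of $a$ which is $\le0$ at all the points $a^l$. It is therefore negative on $O$. Thus the bundle is $a$-stable for all $a\in O$, and Theorem \ref{MS} gives $(a,z)\in Y$.
\end{proof}

\section{Action-Angle Coordinates on Moduli Spaces}

In this Section we prove the main theorems, first for a pair of pants and then for all surfaces by gluing.

\subsection{A Pair of Pants}

\begin{theorem}\label{pants}
There is a $T_0$-equivariant symplectic open embedding $e:\Delta^\circ\times\T\to\Ncal$ with $\mu\circ e=a$. For every generic $a\in\Alc^3$, the image of $e$ has full measure in $\mu^{-1}(a)$.
\end{theorem}

\begin{proof}
The embedding exists by Theorem \ref{criterion} and Propositions \ref{normalform} and \ref{hypotheses}.

Let $a$ be generic with $\mu^{-1}(a)\ne\emptyset$. Then all points near $a$ are generic and lie in the image of $\mu$. By Theorem \ref{volume} and Lemma \ref{count}, the rational ones lie in $\overline\Hcal$. Since $\Hcal$ is open and convex, it follows that $a\in\Hcal$. The map $e$ induces a symplectic open embedding
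$$
\Delta^\circ_a\times(\R/\Z)^n\longrightarrow\Mcal(a).
$$
The volumes of both sides are continuous functions of a generic $a\in\Hcal$. They agree for rational $a$ by Lemma \ref{count} and Theorem \ref{volume}. Hence they agree for all generic $a\in\Hcal$, and the image has full measure.
\end{proof}

\subsection{Gluing}

Let $\Sigma$ be as in Section \ref{modulisection}. Let $\Gamma$ be a pants decomposition of $\Sigma$, with set of pants $\mathsf V$ and set of interior curves $\mathsf E$. A point of $\Lambda^{\mathsf V}$ or of $\Delta^{\mathsf V}$ assigns a label in $\ttt$ to each side of each curve, and to each boundary circle of $\Sigma$.

\begin{definition}
Let $\Lambda_\Gamma\subset\Lambda^{\mathsf V}$ and $\Delta_\Gamma\subset\Delta^{\mathsf V}$ be the subsets on which the two labels $a,a'$ of each curve satisfy $a'=a^*$. Put $\T_\Gamma=\Hom(\Lambda_\Gamma,\R/\Z)$, and let $\Delta_\Gamma^\circ$ be the interior of $\Delta_\Gamma$ in $\Lambda_\Gamma\otimes\R$.
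\tria\end{definition}

\begin{lemma}\label{nonempty}
We have $\Delta_\Gamma^\circ=(\Delta^\circ)^{\mathsf V}\cap(\Lambda_\Gamma\otimes\R)$. This set contains a point at which the labels of every pair of pants are generic.
\end{lemma}

\begin{proof}
The Verlinde numbers do not change if we permute the three weights or dualize all of them. So the convex set $\Hcal$ has the same symmetries. By averaging, it contains a point $(a,a,a)$ with $a=a^*$. Give all curves and boundary circles the label $a$. This shows that $(\Delta^\circ)^{\mathsf V}$ meets $\Lambda_\Gamma\otimes\R$, and the first claim follows by convexity.

Each pair of pants has a circle which is not glued to another circle of the same pair of pants. The label of this circle can be varied while the other two stay fixed. Each of the finitely many equations defining non-generic triples involves all three labels. So a small perturbation of the labels makes all triples generic, and keeps them in $\Hcal$.
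\end{proof}

We recall the gluing of moduli spaces \cite{HJ,MW}. A flat connection with regular holonomy along a curve can be brought to the form $a\,d\vartheta$, $a\in\Alc$, near that curve, and the frame is unique up to $T$. The angular coordinates on the two sides are opposite. After conjugating by $\overline w_0$ on one side, the two labels are $a$ and $a^*$. Let $T^{\mathsf E}$ act on $\Ncal^{\mathsf V}$ so that each factor acts by $(t,w_0t)$ on the two sides of its curve. The moment map of this action has components $a+w_0a'$. The symplectic quotient at $0$ is the open subset of $\Ncal(\Sigma)$ on which all curves have regular holonomy. If $\Sigma$ is closed, one keeps only the points whose stabilizer in $T^{\mathsf E}$ is $Z$.

\begin{proof}[Proof of Theorems \ref{I1} and \ref{I2}]
Theorem \ref{pants} gives a $T^{\mathsf E}$-equivariant symplectic open embedding
$$
e^{\mathsf V}:(\Delta^\circ\times\T)^{\mathsf V}\to\Ncal^{\mathsf V}
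$$
which preserves all labels. Since $\Sigma$ is connected, the kernel of $T^{\mathsf E}\to\T^{\mathsf V}$ is the diagonal $Z$ if $b=0$, and it is trivial if $b>0$. The characters of $\T^{\mathsf V}$ which are trivial on $T^{\mathsf E}$ form the lattice $\Lambda_\Gamma$. By Lemma \ref{nonempty}, the symplectic quotient of the source is therefore $\Delta_\Gamma^\circ\times\T_\Gamma$. We obtain a symplectic open embedding
$$
e_\Gamma:\Delta_\Gamma^\circ\times\T_\Gamma\to\Ncal(\Sigma)
$$
which preserves the labels of the curves and of the boundary circles.

Let $\Ncal'\subset\Ncal(\Sigma)$ be the set where all curves have regular holonomy and every pair of pants has generic labels. Consider the products
$$
\prod_{\alpha}(1-t^\alpha),\qquad \prod_{i,w_1,w_2,w_3}\big(1-t_1^{w_1\omega_i}t_2^{w_2\omega_i}t_3^{w_3\omega_i}\big),
$$
where $\alpha$ runs over all roots. They are $W$-invariant in each variable, so they are polynomials in characters of $K$. Evaluate the first on the holonomy of each curve, and the second on the holonomies of each pair of pants. The product of the results is a real analytic function on $\Ncal(\Sigma)$ whose zero set is the complement of $\Ncal'$. By Lemma \ref{nonempty}, the set $\Ncal'$ is non-empty. Since $\Ncal(\Sigma)$ is connected, $\Ncal'$ has full measure.

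Over generic labels, the zero level set of the moment map of $T^{\mathsf E}$ is a manifold on which the labels define a submersion. Its fibers are products of level sets $\mu^{-1}(a)\subset\Ncal$ with $a$ generic. By Theorem \ref{pants}, the image of $e^{\mathsf V}$ has full measure in each fiber. By Fubini's theorem, the image of $e_\Gamma$ has full measure in $\Ncal'$, and so in $\Ncal(\Sigma)$. In particular it is dense. This proves Theorem \ref{I1} and the first part of Theorem \ref{I2}.

Finally, let $a\in\Alc^b$ be a regular value of the boundary labels with $\Mcal(\Sigma,a)\neq\emptyset$. Then $a$ is an interior point of their image. By density, this image lies in the projection of $\Delta_\Gamma$. So $a$ lies in the projection of $\Delta_\Gamma^\circ$. Reducing $e_\Gamma$ by $T^b$ gives a symplectic open embedding
$$
(\Delta^\circ_\Gamma)_a\times(\T_\Gamma/T^b)\longrightarrow\Mcal(\Sigma,a).
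$$
By Fubini's theorem, the volumes of the two sides agree for almost all values near $a$. Both are continuous, so they agree at $a$.
\end{proof}

\begin{remark}
Let $\Sigma$ be closed. By factorization \cite{TUY}, the dimension of the space of conformal blocks of level $k$ on $\Sigma$ is the number of points of $\Lambda_\Gamma\cap\Lambda(k)^{\mathsf V}$. These are lattice points of $k\Delta_\Gamma$. By \eqref{khov}, for every compact $X\subset\Delta_\Gamma^\circ$ and all large $k$ they include every lattice point of $kX$. For $K={\rm SU}(2)$ they are all the lattice points of $k\Delta_\Gamma$, which is the count made in \cite{JW1}.
\end{remark}

\end{document}
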